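# Time homogeneity of the Swiss cheese down to the optimal scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** Condition a simple random walk on $\mathbb Z^3$ to visit $\varepsilon n$ fewer sites than expected in $n$ steps. Asselah and Schapira proved that, for small $\varepsilon$, it folds in every time window of length $K_0\varepsilon n$, and conjectured the same for windows of length $n^\alpha$, $\alpha>2/3$. We prove this for every $\varepsilon$, with exact constants, for all windows longer than $Cn^{2/3}\log n$. We show that it fails at length $cn^{2/3}\log n$. We also prove that the optimal profile is unique for every $\varepsilon$, and that the local statistics of the range are those of random interlacements. The results extend to $d=4$, and to $d\ge5$ above a threshold in $\varepsilon$.

## 1. Introduction

Let $S$ be simple random walk on $\mathbb Z^d$, $d\ge3$, with escape probability $\kappa$. Put $\mathbb T=\{0,\dots,n-1\}$ and $N=n^{1/d}$. For $U\subset\mathbb T$ write
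$$R(U)=\{S_k:k\in U\},\qquad R=R(\mathbb T),\qquad X(U)=|R(U)\cap R(U^c)|,$$
where $U^c=\mathbb T\setminus U$. Fix $\varepsilon\in(0,\kappa)$ and integers $b_n$ with $b_n/n\to\kappa-\varepsilon$. Set
$$\mathcal A=\{|R|\le b_n\},\qquad p_n=\mathbb P(\mathcal A),\qquad \mathbb Q_n=\mathbb P(\,\cdot\mid\mathcal A).$$
This covers conditioning on $|R|-\mathbb E|R|\le-\varepsilon n$. For an integer $r\ge1$, let $\mathcal V(\rho,r)$ be the union of the cubes $x+[-r,r)^d$, $x\in2r\mathbb Z^d$, in which $R$ occupies at least a fraction $\rho$ of the sites.

Define $G(u)=\kappa u-1+e^{-\kappa u}$, $\Gamma(\psi)=\int G(\psi^2)$, $\mathcal E(\psi)=\frac1{2d}\int|\nabla\psi|^2$, and
$$\mathcal I=\inf\{\mathcal E(\psi):\psi\in H^1(\mathbb R^d),\ \|\psi\|_2\le1,\ \Gamma(\psi)\ge\varepsilon\}.\tag{1.1}$$
Requiring $\|\psi\|_2=1$ gives the same value, since missing mass can be spread thinly.

### Previous results

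Van den Berg, Bolthausen and den Hollander [4] (for the Wiener sausage) and Phetpradap [12] (for the walk) proved that $\log p_n\sim-\mathcal I N^{d-2}$. The heuristic description of the conditioned path in [4] is known as the Swiss cheese. Asselah and Schapira [1, 3] showed that part of the path folds into a ball-like region. The two results closest to ours are the following.

* **Asselah–Schapira [2].** In $d=3$ there are constants $\beta,K_0$ such that, for small $\varepsilon$ and $r\le\varepsilon^{5/6}n^{1/3}$, with $\mathbb Q_n$-probability tending to one,
$$|R(I)\cap R(I^c)\cap\mathcal V(\beta\varepsilon,r)|\ge\varepsilon|I|/8$$
for all intervals $I$ of length $\lfloor K_0\varepsilon n\rfloor$. They conjecture a result of this kind for lengths $n^\alpha$, $\alpha\in(2/3,1)$.
* **Erhard–Poisat [9].** The minimizer is unique up to translation for *almost every* $\varepsilon$ if $d=3$, and for almost every $\varepsilon>(1-2/d)\kappa$ if $d\ge4$. For these $\varepsilon$, the occupation measure of a skeleton of the whole path concentrates near the minimizer. They leave uniqueness for all $\varepsilon$ open in $d=3,4$.

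A link with random interlacements was proposed by Sznitman [14]. Couplings with interlacements are known for certain tilted or confined walks [6, 8].

### New results

**Theorem 1 (uniqueness).** *There is $\varepsilon_d\in[0,(1-2/d)\kappa)$, with $\varepsilon_3=\varepsilon_4=0$, such that for every $\varepsilon\in(\varepsilon_d,\kappa)$, problem (1.1) has a unique nonnegative minimizer $\varphi$ up to translation. It is positive and radial, with $\|\varphi\|_2=1$ and $\Gamma(\varphi)=\varepsilon$. For $0<\varepsilon<\varepsilon_d$ one has $\mathcal I=c_d\varepsilon^{1-2/d}$, and there is a minimizer of norm less than one.*

The last regime is the one in which [4] predicts a time-inhomogeneous strategy. **From now on $\varepsilon\in(\varepsilon_d,\kappa)$**, and $\varphi$ is centred at $0$.

Let $z\in\mathbb Z^d$ be the coordinatewise lower median of $(S_k)_{k\in\mathbb T}$. We identify densities with measures, and use the norm
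$$\|\nu\|=\sup\{|\langle f,\nu\rangle|:\ |f|\le1,\ \operatorname{Lip}f\le1\}.$$
Define a continuous function on $[0,1]$ by
$$\theta(t)=\frac1t\int(1-e^{-\kappa t\varphi^2})(1-e^{-\kappa(1-t)\varphi^2}),\qquad\theta(0)=\kappa\int\varphi^2(1-e^{-\kappa\varphi^2}).$$
Since $G(u)<uG'(u)<2G(u)$ for $u>0$, we have $\varepsilon<\theta(0)<2\varepsilon$. We write "w.h.p." for "with $\mathbb Q_n$-probability tending to one".

**Theorem 2 (all windows).** *For every $\eta>0$ there is $C_\eta$ such that w.h.p. the following hold simultaneously for all intervals $I\subset\mathbb T$ with $|I|\ge C_\eta n^{2/d}\log n$:*

*(i) $\displaystyle\Big\|\frac1{|I|}\sum_{k\in I}\delta_{(S_k-z)/N}-\varphi^2\Big\|\le\eta$;*

*(ii) $\big|X(I)/|I|-\theta(|I|/n)\big|\le\eta$;*

*(iii) for all $\rho\in(0,1)$ and all integers $1\le r\le n$,*
$$\big|(R(I)\cap R(I^c))\setminus\mathcal V(\rho,r)\big|\le\big(2\rho+2d\,\mathcal I\,r^2N^{-2}+\eta\big)|I|.$$

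**Theorem 3 (the scale is optimal).** *There is $c>0$ with the following property. If $L_n$ are integers with $L_n/n^{2/d}\to\infty$ and $L_n\le cn^{2/d}\log n$, then for every $\eta>0$, w.h.p. some interval $I$ of length $L_n$ has $X(I)\le\eta|I|$.*

**Theorem 4 (local picture).** *For every finite $K\subset\mathbb Z^d$ and $g\in C_c(\mathbb R^d)$, in $\mathbb Q_n$-probability,*
$$\frac1n\sum_xg\Big(\frac{x-z}N\Big)\mathbf 1\{R\cap(x+K)=\emptyset\}\longrightarrow\int g\,e^{-\operatorname{cap}(K)\varphi^2}.$$

Random interlacements at level $u$ avoid $K$ with probability $e^{-u\operatorname{cap}(K)}$. By inclusion–exclusion, every finite pattern therefore occurs in $R$ near $z+Nx$ with its interlacement frequency at level $\varphi^2(x)$.

The theorem of [2] is contained in the following corollary.

**Corollary 5.** *Let $d=3$. There are $\varepsilon_0,c>0$ such that for each $\varepsilon<\varepsilon_0$, w.h.p.*
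$$|R(I)\cap R(I^c)\cap\mathcal V(\varepsilon/20,r)|\ge\varepsilon|I|/8$$
*for all intervals with $C(\varepsilon)n^{2/3}\log n\le|I|\le n/2$ and all $1\le r\le c\varepsilon^{1/6}n^{1/3}$.*

*Proof.* Testing (1.1) with $L^2$-normalized dilates of a bump function gives $\mathcal I\le C\varepsilon^{2/3}$ for small $\varepsilon$, with $C$ absolute. By Sobolev's inequality, $\int\varphi^6\le C\varepsilon^2$. Use $1-e^{-(1-t)x}\ge(1-t)(1-e^{-x})$ and $1-e^{-x}\ge x-x^2/2$. For $t\le1/2$ and small $\varepsilon$ they give
$$\theta(t)\ge(1-t)\Big(\theta(0)-\int\varphi^6\Big)\ge\varepsilon/3.$$
Choose $c$ so that $6\mathcal Ir^2N^{-2}\le\varepsilon/20$, and apply (ii) and (iii) with $\eta=\varepsilon/40$. ∎

### Method and conventions

A bad window of length $L$ costs only $e^{-cL/N^2}$, which the large deviation principle cannot detect when $L=o(n)$. We instead freeze the path outside the window and a second interval, the *reservoir*, of length $ML$. We choose the reservoir so that the number of new sites allowed to the two pieces is typical, up to a relative error $O(1/M)$. The hard constraint then acts like an exponential tilt, up to a factor $n^Ce^{CL/(MN^2)}$. For large $M$, a spectral gap beats this factor.

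Below, constants depend only on $d$ and $\varepsilon$ unless indicated. Estimates hold for $n$ large, given all other fixed parameters. We put $\hat S_k=S_k/N$, $\ell=\lfloor N^2\rfloor$, and
$$\pi_I=\frac1{|I|}\sum_{k\in I}\delta_{\hat S_k},\qquad\nu_U=\frac1n\sum_{x\in R(U)}\delta_{x/N},\qquad\Lambda(W)=\sup_{\|\psi\|_2=1}\Big\{\int W\psi^2-\mathcal E(\psi)\Big\}.$$

## 2. The variational problem

Let $p=2+4/d$ and $d^*=d/(d-2)$. Since $|\frac d{ds}G(s^2)|\le C|s|^{p-1}$, the functional $\Gamma$ is continuous on $L^p$. By the Gagliardo–Nirenberg inequality,
$$\Gamma(\psi)\le C\|\psi\|_p^p\le C\mathcal E(\psi)\|\psi\|_2^{4/d}.\tag{2.1}$$
For $\omega\in[0,\kappa)$ set
$$\Phi_\omega(\psi)=\Gamma(\psi)-\omega\|\psi\|_2^2,\qquad F(\omega)=\sup_{\psi\in H^1\setminus\{0\}}\frac{\Phi_\omega(\psi)}{\mathcal E(\psi)^{d^*}}.$$
The quotient is invariant under dilations $\psi\mapsto\psi(\cdot/h)$. Comparing constrained minimizers with least-action solutions is a familiar idea; see e.g. [11]. The use of the Serrin–Tang theorem for this nonlinearity is due to [9].

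**Lemma 2.1.** *For $\omega\in(0,\kappa)$ we have $0<F(\omega)<\infty$. The nonnegative maximizers are the translates and dilates of one positive radial function $w_\omega$, normalized by $\mathcal E(w_\omega)=1$.*

*Proof.* Let $f(s)=s(G'(s^2)-\omega)$. It is odd and smooth, has $f'(0)<0$, grows linearly, and its primitive is somewhere positive. Under these conditions, Berestycki and Lions [5, Theorem 2] show that $\mathcal E$ attains its minimum on $\{\Phi_\omega=1\}$. So $F(\omega)$ is positive, finite and attained.

A nonnegative maximizer solves
$$-\tfrac1{2d}\Delta\psi=\mu f(\psi),\qquad\mu=\frac{\mathcal E(\psi)}{d^*\Phi_\omega(\psi)}>0.\tag{2.2}$$
As $|f(s)|\le\kappa|s|$, elliptic regularity and the maximum principle show that $\psi$ is positive, $C^2$, Lipschitz, and tends to $0$ at infinity. A dilate of $\psi$ solves $\Delta u+f(u)=0$. Since $f$ is smooth and $f'(0)<0$, positive decaying solutions are radial about a point [10].

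Serrin and Tang [13, Theorem 1] prove that there is at most one positive decaying radial solution if, for some $s_0>0$, one has $f\le0$ on $(0,s_0]$, $f>0$ on $(s_0,\infty)$, and $sf'(s)/f(s)$ is nonincreasing on $(s_0,\infty)$. Here $s_0$ is defined by $G'(s_0^2)=\omega$, and
$$\frac{sf'(s)}{f(s)}=1+\frac{2(y+\kappa s_0^2)}{e^y-1},\qquad y=\kappa(s^2-s_0^2),$$
which decreases in $y>0$. ∎

**Proof of Theorem 1.** Put $e(\omega)=\Gamma(w_\omega)/\|w_\omega\|_2^2\in(\omega,\kappa)$, and define $\varepsilon_d=\inf_\omega e(\omega)$.

Suppose that $\omega_j\to\omega\in[0,\kappa)$ and that $\|w_{\omega_j}\|_2$ is bounded. Radial $H^1$ functions embed compactly in $L^p$. So along a subsequence the $L^2$ norms converge, and $w_{\omega_j}\to w$ weakly in $H^1$ and strongly in $L^p$. As a supremum of affine functions, $F$ is lower semicontinuous. Hence
$$F(\omega)\le\lim\Phi_{\omega_j}(w_{\omega_j})\le\Phi_\omega(w)\le F(\omega)\mathcal E(w)^{d^*}\le F(\omega).$$
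Thus $w$ is a maximizer with $\mathcal E(w)=1$. If $\omega>0$, then $w=w_\omega$ and $\|w_{\omega_j}\|_2\to\|w_\omega\|_2$.

By (2.1), $e(\omega)\|w_\omega\|_2^{2-4/d}\le C$. So the norms are locally bounded in $\omega\in(0,\kappa)$, and $e$ is continuous there. Also $e(\omega)\to\kappa$ as $\omega\to\kappa$. Each $\varepsilon\in(\varepsilon_d,\kappa)$ therefore equals $e(\omega)$ for some $\omega>0$. Let $\varphi$ be the dilate of $w_\omega$ of norm one. For $\psi$ admissible in (1.1),
$$F(\omega)\mathcal E(\psi)^{d^*}\ge\Phi_\omega(\psi)\ge\varepsilon-\omega=F(\omega)\mathcal E(\varphi)^{d^*}.\tag{2.3}$$
Equality forces $\psi$ to be a maximizer of norm one. This proves existence and uniqueness.

Finally suppose $\varepsilon_d>0$. Then the norms stay bounded as $\omega\to0$. We obtain a maximizer $0\le w\in H^1$ for $\omega=0$, with $\Gamma(w)\ge\varepsilon_d\|w\|_2^2$. By (2.2) it is positive and superharmonic, so $w(x)\ge c|x|^{2-d}$ for $|x|\ge1$. Since $w\in L^2$, this forces $d\ge5$.

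Differentiating the quotient along $t\mapsto tw$ gives $d^*\Gamma(w)=\int w^2G'(w^2)<\kappa\|w\|_2^2$, so $\varepsilon_d<\kappa/d^*$. For $\varepsilon<\varepsilon_d$, the dilate of $w$ with $\Gamma=\varepsilon$ has norm less than one and attains $\mathcal I=(\varepsilon/F(0))^{1/d^*}$. ∎

**Lemma 2.2.** *Suppose $\psi_j\ge0$, $\|\psi_j\|_2=1$, $\liminf\Gamma(\psi_j)\ge\varepsilon$ and $\limsup\mathcal E(\psi_j)\le\mathcal I$. Then a subsequence converges to $\varphi$ in $L^2$ after translations.*

*Proof.* The sequence is bounded in $H^1$ and bounded away from $0$ in $L^p$. By Lions' vanishing lemma, a translated subsequence converges weakly and a.e. to some $\psi\ne0$. Put $\chi_j=\psi_j-\psi$. Then $\mathcal E(\psi)+\mathcal E(\chi_j)\le\mathcal I+o(1)$. The Brezis–Lieb lemma [7] gives $\Gamma(\psi_j)=\Gamma(\psi)+\Gamma(\chi_j)+o(1)$, and the same splitting holds for $\|\cdot\|_2^2$. By (2.3),
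$$F(\omega)\mathcal I^{d^*}\le\Phi_\omega(\psi_j)+o(1)\le F(\omega)\big(\mathcal E(\psi)^{d^*}+\mathcal E(\chi_j)^{d^*}\big)+o(1).$$
Since $d^*>1$ and $\mathcal E(\psi)>0$, we get $\mathcal E(\chi_j)\to0$. Then $\Gamma(\chi_j)\to0$ by (2.1). So $\psi$ is a minimizer. It has norm one, which makes the convergence strong. ∎

Let $\mu>0$ be the constant in (2.2) for $\varphi$, and set
$$V=\kappa e^{-\kappa\varphi^2}=\kappa-G'(\varphi^2),\qquad v=\int V\varphi^2=\kappa-\theta(0).$$

**Lemma 2.3.** *(a) We have $\Lambda(-\mu V)=-\mathcal I-\mu v$, and $\varphi$ is the only nonnegative maximizer. For bounded $f$,*
$$\Lambda(-\mu V+f)\le-\mathcal I-\mu v+\int f\varphi^2+C\|f\|_\infty^2.$$
*(b) For small $|y|$ there is $\psi_y\in H^1$ of norm one with*
$$\int V\psi_y^2=v+y,\qquad\mathcal E(\psi_y)\le\mathcal I-\mu y+Cy^2.$$

*Proof.* (a) The operator $\frac1{2d}\Delta-\mu V$ has essential spectrum $(-\infty,-\mu\kappa]$. By (2.2), $\varphi$ is a positive eigenfunction with eigenvalue $-\mu\kappa+\mu\omega$. This is therefore the top eigenvalue, and it is simple with a gap $g>0$.

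Let $\psi$ have norm one, and let $\chi$ be its component orthogonal to $\varphi$. The quadratic form at $\psi$ is at most $-\mathcal I-\mu v-g\|\chi\|_2^2$, while $\int f(\psi^2-\varphi^2)\le4\|f\|_\infty\|\chi\|_2$. Optimize over $\|\chi\|_2$.

(b) Since $V$ is not constant, there is $\chi\in H^1$ with $\int\chi\varphi=0$ and $\int V\chi\varphi\ne0$. Consider $\psi=(\varphi+t\chi)/\|\varphi+t\chi\|_2$. At $t=0$, the derivative of $\int V\psi^2$ is nonzero and that of $\mathcal E(\psi)+\mu\int V\psi^2$ vanishes. Reparametrize by $y$. ∎

## 3. Estimates for the unconditioned walk

The first lemma is a form of the Donsker–Varadhan bounds that is uniform in the time scale.

**Lemma 3.1.** *(a) Uniformly over starting points, intervals $I$ with $|I|\le n$, and $W$ with $|W|,\operatorname{Lip}W\le A$,*
$$\mathbb E\exp\Big(N^{-2}\sum_{k\in I}W(\hat S_k)\Big)\le n^d\exp\big((\Lambda(W)+o(1))|I|/N^2\big).$$
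*(b) Fix a bounded Lipschitz $W$, a function $\psi\in H^1$ of norm one, $\eta>0$ and $D\ge1$. There is $T_0$ such that for $m\ge T_0N^2$ and $|x|\le DN$,*
$$\mathbb P_x\Big(\frac1m\sum_{k=1}^mW(\hat S_k)\le\int W\psi^2+\eta,\ |\hat S_m|\le1\Big)\ge e^{-(\mathcal E(\psi)+\eta)m/N^2}.$$

*Proof.* (a) Let $P$ be the transition operator and $w=N^{-2}W(\cdot/N)$. For $h\in\ell^2(\mathbb Z^d)$ of norm one, put $\mathcal D=\langle h,(1-P)h\rangle$. We claim that
$$N^2\Big(\sum wh^2-\mathcal D\Big)\le\Lambda(W)+o(1).$$
This is trivial if $N^2\mathcal D>2A$, because $\Lambda(W)\ge-A$. Otherwise let $\psi$ be the multilinear interpolation of $N^{d/2}h(N\cdot)$. Jensen's inequality gives $\mathcal E(\psi)\le N^2\mathcal D$, and $\psi$ is within $O(1/N)$ in $L^2$ of the piecewise constant interpolation. The claim follows.

The symmetric operator $e^{w/2}Pe^{w/2}$ has nonnegative entries, so its norm is
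$$\sup_h\frac{\langle h,Ph\rangle}{\sum e^{-w}h^2}\le\sup_h\frac{1-\mathcal D}{1-\sum wh^2}\le1+\frac{\Lambda(W)+o(1)}{N^2}.$$
At most $(2n+1)^d$ sites are reachable in $n$ steps, so Cauchy–Schwarz gives (a).

(b) By approximation, assume that $\psi$ is smooth, positive, and Gaussian outside a compact set. Let $\beta$ be Brownian motion with generator $\frac1{2d}\Delta$. Adding the drift $\frac1d\nabla\log\psi$ gives an ergodic diffusion with invariant law $\psi^2$. Relative to it, the Brownian law has density
$$\frac{\psi(\beta_0)}{\psi(\beta_t)}\exp\int_0^t\frac{\Delta\psi}{2d\,\psi}(\beta_s)\,ds.$$
By the ergodic theorem, for all $t\ge t_0$ and all starting points $|x|\le D$, the event
$$\Big\{\frac1t\int_0^tW(\beta_s)\,ds<\int W\psi^2+\frac\eta2,\ |\beta_t|<\frac12\Big\}$$
has Brownian probability at least $e^{-(\mathcal E(\psi)+\eta/2)t}$. Cut $m$ into pieces with lengths between $t_0N^2$ and $3t_0N^2$. Apply Donsker's theorem on each piece, and use the Markov property. ∎

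Fix a smooth symmetric probability density $q$ supported in the unit ball, and let $q_a=a^{-d}q(\cdot/a)$. For bounded $F:\mathbb Z^d\to\mathbb R$ put
$$F^{(a)}(x)=\frac1n\sum_yq_a\Big(\frac{x-y}N\Big)F(y).$$
A *block* is a time interval of length at most $\ell$. For a finite set $K$ and a block $B$, define
$$\Delta(F,B)=\sum_{x\in R(B)-K}F(x)-\operatorname{cap}(K)\sum_{k\in B}F^{(a)}(S_k).$$
Recall that $\operatorname{cap}(\{0\})=\kappa$.

**Lemma 3.2.** *Given $K$ and $A$, for all sufficiently small $a$ and then all large $n$,*
$$\mathbb E\exp\big(A|\Delta(F,B)|/N^2\big)\le2,$$
*uniformly over starting points, blocks, and $|F|\le1$.*

*Proof.* Since $|\Delta|\le C_KN^2$, it suffices to prove $\mathbb E|\Delta|\le C_K(\sqrt a+o(1))N^2$.

Decompose according to the last visit to $x+K$. The first sum in $\Delta$ becomes
$$\sum_{e\in K}\sum_{k\in B}F(S_k-e)\,\mathbf 1\{S_{k'}-S_k+e\notin K\text{ for all }k'\in B,\ k'>k\}.$$
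Replace the indicator by the one, $\zeta_k$, that tests only $k<k'\le k+j$. Its mean $c_j(e)$ decreases to an escape probability $c(e)$, and $\sum_ec(e)=\operatorname{cap}(K)$. For each $e$ the replacement costs at most $j+\ell(c_j(e)-c(e))$ in $L^1$. The centred variables $F(S_k-e)(\zeta_k-c_j(e))$ are orthogonal at time distance at least $j$. Letting $j\to\infty$ slowly, the first sum equals
$$\sum_{e\in K}c(e)\sum_{k\in B}F(S_k-e)$$
up to an $L^1$ error $o(N^2)$.

Now let $f=F(\cdot-e)-F^{(a)}$. Shifting the kernel of $P^k+P^{k+1}$ by $y$ changes it by at most $C|y|/\sqrt k$ in $\ell^1$. Therefore
$$\|(P^k+P^{k+1})f\|_\infty\le C(aN+|e|)/\sqrt k+o(1).$$
Summing over $k$ gives $\|\sum_{k<j}P^kf\|_\infty\le(Ca+o(1))N^2$ for all $j\le\ell$. By the Markov property,
$$\mathbb E\Big(\sum_{k\in B}f(S_k)\Big)^2\le2\,\mathbb E\sum_{k\in B}f(S_k)\sum_{k'\in B,\,k'\ge k}f(S_{k'})\le(Ca+o(1))N^4.\qquad∎$$

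Let $\mathcal W_A$ be the set of functions with $|W|,\operatorname{Lip}W,\|W\|_1\le A$. We need the following fact.

**Covering fact.** *For $\gamma>0$, the set $\mathcal W_A$ can be split into at most $n^{C(A,\gamma)}$ cells of diameter at most $\gamma$ in the supremum norm on $[-n,n]^d$.*

Indeed, use a grid of cubes on which every $W$ oscillates by at most $\gamma/4$. For each $W$, only boundedly many cubes meet $\{|W|>\gamma/2\}$. Record these cubes and a rounded value on each.

Fix a partition of $\mathbb T$ into consecutive blocks $B_j$, all but the last of length $\ell$. For weights $\alpha_j\in[0,1]$ put
$$\pi^\alpha=\frac1n\sum_j\alpha_j\sum_{k\in B_j}\delta_{\hat S_k},\qquad H(x)=\operatorname{cap}(K)\,(q_a*\pi^\alpha)(x/N),$$
$$Z(x)=\prod_j\big(1-\alpha_j\chi_j(x)\big),\qquad\chi_j=\mathbf 1_{R(B_j)-K}.$$

**Lemma 3.3.** *Given $K,\eta,A$, for all sufficiently small $a$ and then all large $n$, uniformly over deterministic $\alpha$ and $g:\mathbb Z^d\to[-1,1]$,*
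$$\mathbb P\Big(\Big|\sum_xg(x)\big(Z(x)-e^{-H(x)}\big)\Big|>\eta n\Big)\le e^{-AN^{d-2}}.$$

*Proof.* Let $H_j$ be the contribution of the first $j$ blocks to $H$, and let $h_j=H_j-H_{j-1}$. Then $\sum_xH\le C_Kn$ and $\max_j\|h_j\|_\infty\le C_{K,a}\ell/n\to0$. Fix a large $u$. Set $\Psi_0=1$ and, at each site,
$$\Psi_j=\begin{cases}\Psi_{j-1}(1-\alpha_j\chi_j)e^{h_j}&\text{if }H_{j-1}<u,\\ \Psi_{j-1}&\text{otherwise.}\end{cases}$$
The final value $\Psi$ satisfies $0\le\Psi\le e^H$, and $\Psi=Ze^H$ on $\{H<u\}$. Since $|\{H\ge u\}|\le C_Kn/u$, we may choose $u=u(K,\eta)$ so that the sum in the lemma is within $\eta n/4$ of
$$\sum_xge^{-H}(\Psi-1).$$
Summing increments also gives $\sum_x|\Psi-1|\le C_Ke^un$.

For a deterministic $f$ with $|f|\le1$, expanding $e^{h_j}$ yields
$$\sum_xf(\Psi-1)=-\sum_j\Delta(F_j,B_j)+o(n),\qquad F_j=f\alpha_j\Psi_{j-1}\mathbf 1_{\{H_{j-1}<u\}}.$$
Here $|F_j|\le e^u$, and $F_j$ is determined by the earlier blocks. There are at most $2N^{d-2}$ blocks. Apply Lemma 3.2 successively, with a large constant, and then Markov's inequality. For small $a$ we get
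$$\mathbb P\Big(\Big|\sum_xf(\Psi-1)\Big|>\eta n/2\Big)\le e^{-(A+1)N^{d-2}}.$$
Finally, $\operatorname{cap}(K)\,q_a*\pi^\alpha\in\mathcal W_{C(K,a)}$. By the covering fact, on $\{\Psi\ne1\}$ the function $ge^{-H}$ is within $\eta/(4C_Ke^u)$ of one of polynomially many deterministic $f$. A union bound finishes the proof. ∎

## 4. The macroscopic picture

Take $K=\{0\}$ and $\alpha\equiv g\equiv1$ in Lemma 3.3, and replace a Riemann sum by its integral. For any $\eta,A$ and all small $a$,
$$\mathbb P\Big(\Big|\kappa-\frac{|R|}n-\int G(q_a*\pi_{\mathbb T})\Big|>\eta\Big)\le e^{-AN^{d-2}}.\tag{4.1}$$

We first recover the known lower bound
$$p_n\ge e^{-(\mathcal I+o(1))N^{d-2}}.\tag{4.2}$$
For small $y<0$, convexity of $G$ gives $\Gamma(\psi_y)\ge\varepsilon+|y|$. So for small $a$, the function $u=q_a*\psi_y^2$ has $\int G(u)\ge\varepsilon+3|y|/4$. With $W=q_a*G'(u)$, convexity also gives
$$\int G(q_a*\pi_{\mathbb T})\ge\int G(u)+\langle W,\pi_{\mathbb T}-\psi_y^2\rangle.$$
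Apply Lemma 3.1(b) to $-W$, and apply (4.1), both with $\eta=|y|/4$. Letting $y\to0$ proves (4.2).

We call $S-z$ the *centred path*.

**Proposition 4.1.** *For the centred path, $\sup_I\frac{|I|}n\|\pi_I-\varphi^2\|\to0$ in $\mathbb Q_n$-probability, where $I$ ranges over intervals.*

*Proof.* We begin with the uncentred path. Fix $h$, and split $\mathbb T$ into intervals $I_1,\dots,I_h$ of length $n/h+O(1)$. For any $A,\eta$, w.h.p.
$$\sup_{W_1,\dots,W_h\in\mathcal W_A}\ \frac1h\sum_i\big(\langle W_i,\pi_{I_i}\rangle-\Lambda(W_i)\big)\le\mathcal I+\eta.\tag{4.3}$$
Indeed, by Lemma 3.1(a) and (4.2), a fixed tuple gives a value above $\mathcal I+\eta/2$ with $\mathbb Q_n$-probability at most $e^{-\eta N^{d-2}/4}$. In each cell of a fine covering, choose a function nearly minimizing $\Lambda$, and take a union bound.

The expression under the supremum equals
$$\inf_{u_1,\dots,u_h}\frac1h\sum_i\big(\langle W_i,\pi_{I_i}-u_i\rangle+\mathcal E(\sqrt{u_i})\big),$$
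where the $u_i$ are probability densities with $\sqrt{u_i}\in H^1$. This functional is convex in $(u_i)$. It is affine and continuous in $(W_i)$ on $\mathcal W_A^h$, which is convex and compact for locally uniform convergence. By the minimax theorem, on (4.3) there are densities $u_i$ with
$$\frac1h\sum_i\Big(\mathcal E(\sqrt{u_i})+A\sup_{W\in\mathcal W_1}|\langle W,\pi_{I_i}-u_i\rangle|\Big)\le\mathcal I+2\eta.$$

A diagonal argument, using also (4.1) and (4.2), gives sets $\Omega_n$ with $\mathbb Q_n(\Omega_n)\to1$ and the following property. For every sequence of paths from $\Omega_n$ there are densities $u_{n,i}$ such that:

* $\limsup\frac1h\sum_i\mathcal E(\sqrt{u_{n,i}})\le\mathcal I$;
* $\sup_{W\in\mathcal W_1}|\langle W,\pi_{I_i}-u_{n,i}\rangle|\to0$ for each $i$;
* for each $\eta>0$ there is $a>0$ with $\liminf\int G(q_a*\pi_{\mathbb T})\ge\varepsilon-\eta$.

Put $u_n=\frac1h\sum_iu_{n,i}$ and $W=q_a*G'(q_a*\pi_{\mathbb T})\in\mathcal W_{C(a)}$. By convexity,
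$$\int G(u_n)\ge\int G(q_a*u_n)\ge\int G(q_a*\pi_{\mathbb T})+\langle W,u_n-\pi_{\mathbb T}\rangle.$$
So Lemma 2.2 applies to $\sqrt{u_n}$. After translations and extraction, $u_n\to\varphi^2$ in $L^1$.

Each $\sqrt{u_{n,i}}$ is bounded in $H^1$, and $u_{n,i}\le hu_n$. After a further extraction, $\sqrt{u_{n,i}}$ therefore converges in $L^2$ to some $\varphi_i$ of norm one. These limits satisfy
$$\frac1h\sum_i\Big(\mathcal E(\varphi_i)+\mu\int V\varphi_i^2\Big)\le\mathcal I+\mu v.$$
By Lemma 2.3(a), every $\varphi_i$ equals $\varphi$.

Thus each translated $\pi_{I_i}$ converges vaguely, hence weakly, to $\varphi^2$. Each coordinate marginal of $\varphi^2$ has unique median $0$, so the translations differ from $z/N$ by $o(1)$. The sequence of paths was arbitrary, so $\max_i\|\pi_{I_i}-\varphi^2\|\to0$ for the centred path, uniformly on $\Omega_n$. Finally let $h\to\infty$. ∎

Consider weights $\alpha\equiv t$ for a fixed $t\in[0,1]$. Consider also the weights $\alpha_j=\mathbf 1\{B_j\subset U\}$, with $t=|U|/n$, where $U$ is an interval or the complement of one. For the centred path, uniformly over these weights and in $\mathbb Q_n$-probability,
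$$\Big\|\frac1n\sum_x(1-Z(x))\delta_{x/N}-\big(1-e^{-\operatorname{cap}(K)t\varphi^2}\big)\Big\|\to0.\tag{4.4}$$
To prove this, note that the measures are positive and the limits form a tight family. So finitely many bounded Lipschitz test functions control the norm to any given precision. Lemma 3.3, (4.2) and a union bound over the polynomially many pairs $(z,\alpha)$ let us replace $Z$ by $e^{-H}$. Then use Proposition 4.1 and
$$\|q_a*\pi^\alpha-t\varphi^2\|_1\le C_a\|\pi^\alpha-t\varphi^2\|+\|q_a*\varphi^2-\varphi^2\|_1,$$
letting $n\to\infty$ and then $a\to0$.

**Proof of Theorem 4.** Take $\alpha\equiv1$ in (4.4). ∎

Call a path *$\delta$-typical* if:

* **(T1)** $\frac{|I|}n\|\pi_I-\varphi^2\|\le\delta$ for every interval $I$;
* **(T2)** $\|\nu_U-(1-e^{-\kappa\varphi^2|U|/n})\|\le\delta$ whenever $U$ or $U^c$ is an interval;
* **(T3)** at least $(v-\delta)n$ sites are visited during exactly one block $B_j$.

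**Proposition 4.2.** *For every $\delta>0$, the centred path is w.h.p. $\delta$-typical.*

*Proof.* Only (T3) remains. Let $n_x$ be the number of blocks visiting $x$. Apply (4.4) with $K=\{0\}$, for $\alpha\equiv1$ and $\alpha\equiv1-t$. This gives
$$\frac1n\sum_{x\in R}t^{n_x}\to\int\big(e^{-\kappa(1-t)\varphi^2}-e^{-\kappa\varphi^2}\big)\ge tv.$$
The left side is at most $t\,|\{x:n_x=1\}|/n+t^2$. Take $t<\delta$. ∎

## 5. Resampling

Let $\mathbf P=\sum_x\mathbb P_x$, with integral $\mathbf E$. It gives equal weight to all nearest-neighbour paths indexed by $\mathbb T$. Centring is injective on paths from the origin. So for any set $\mathcal B$ of paths,
$$\mathbb Q_n(S-z\in\mathcal B)\le\mathbf P(\mathcal A\cap\mathcal B)/p_n.\tag{5.1}$$

Let $U\subsetneq\mathbb T$ have at most two components, and let $\xi$ be the restriction of some path to $U^c$. Write
$$m=|U|,\qquad T=m/N^2,\qquad Y(U)=|R(U)\setminus R(U^c)|,\qquad s=b_n-|R(U^c)|.$$
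The *budget* $s$ depends only on $\xi$, and $\mathcal A=\{Y(U)\le s\}$. The *slack* is $\sigma=b_n-|R|=s-Y(U)$.

Under $P^\xi$, fill each component of $U$ with an independent walk started from the position at the preceding time. If the component contains time $0$, run the walk backwards from the position at the following time instead. Let $\mathcal C$ be the event that the result is a nearest-neighbour path. All fillings are equally likely, so the conditional law under $\mathbf P$ given $\xi$ is $P^\xi(\,\cdot\mid\mathcal C)$.

Call $(U,\xi)$ *$\delta$-regular* if
$$N^2\le m\le\delta n\quad\text{and}\quad\|\nu_{U^c}-(1-e^{-\kappa\varphi^2})\|\le2\delta.$$
For a $\delta$-typical path, the first condition implies the second. Given $D\ge1$, call $(U,\xi)$ *anchored* if $|\hat S_k|\le D$ at every $k\in U^c$ adjacent to $U$.

**Lemma 5.1.** *Given $\eta,A$, for every sufficiently small $a$ there is $\delta>0$ with the following property. Let $(U,\xi)$ be $\delta$-regular, let $U'\subset U$ have at most three components, and fix $\Sigma\subset\mathbb Z^d$. With $P^\xi$-probability at least $1-e^{-AT}$,*
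$$\Big||R(U')\cap\Sigma|-\kappa\sum_{k\in U'}\mathbf 1_\Sigma^{(a)}(S_k)\Big|\le\eta m,\tag{5.2}$$
$$\big||R(U')|-\kappa|U'|\big|\le\eta m,\qquad\Big||R(U')\setminus R(U^c)|-\sum_{k\in U'}V(\hat S_k)\Big|\le\eta m.\tag{5.3}$$

*Proof.* Cut $U'$ into at most $5T$ blocks, listed in the order of sampling. Let $F_j$ be the indicator of the sites of $\Sigma$ not visited in the earlier blocks. Then $|R(U')\cap\Sigma|$ is the sum over $j$ of the sum of $F_j$ over the range of the $j$th block. Also
$$\|F_j^{(a)}-\mathbf 1_\Sigma^{(a)}\|_\infty\le\delta\|q_a\|_\infty\le\eta/2$$
for small $\delta$. By Lemma 3.2 with $K=\{0\}$ and a large constant $A'$, (5.2) fails with probability at most $2^{5T}e^{-A'\eta T/2}$.

For (5.3), apply this with $\eta/2$ to $\Sigma=\mathbb Z^d$ and to $\Sigma=\mathbb Z^d\setminus R(U^c)$. In the second case, regularity and the Lipschitz continuity of $V$ give $|\kappa\mathbf 1_\Sigma^{(a)}(x)-V(x/N)|\le C_a\delta+Ca+o(1)$ uniformly in $x$. ∎

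The essential point in the next proposition is that the error is *quadratic* in $\gamma$.

**Proposition 5.2.** *There is $\gamma_0>0$ such that for each $\gamma\in(0,\gamma_0]$ there is $\delta>0$ with the following property, for every $D$ and all large $n$. Suppose that $(U,\xi)$ is anchored and $\delta$-regular, that the components of $U$ have length at least $N^2\log n$, and that $|s-vm|\le\gamma m$. Then*
$$P^\xi(\mathcal C\cap\mathcal A)\ge n^{-3}\exp\big(\mu s/N^2-(\mathcal I+\mu v+C\gamma^2)T\big).\tag{5.4}$$
*Moreover, for every interval $I\subset U$, every $|t|\le1$, and every $f$ with $|f|,\operatorname{Lip}f\le1$,*
$$E^\xi\Big[e^{(\mu\sigma+t|I|\langle f,\pi_I-\varphi^2\rangle)/N^2}\,\Big|\,\mathcal C\cap\mathcal A\Big]\le n^C\exp\big(C\gamma^2T+Ct^2|I|/N^2\big).\tag{5.5}$$
*The constant $C$ does not depend on $\gamma$ or $D$.*

*Proof.* By Lemma 5.1, for any prescribed $A$ and small $\delta$, the event
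$$\mathcal H=\Big\{\Big|Y(U)-\sum_{k\in U}V(\hat S_k)\Big|\le\gamma^2m\Big\}$$
has $P^\xi(\mathcal H^c)\le e^{-AT}$.

Choose $y\in\gamma^2\mathbb Z$ with $3\gamma^2\le s/m-v-y\le4\gamma^2$. Then $|y|\le2\gamma$, so only finitely many values of $y$ occur. On each component, apply Lemma 3.1(b) to all but the last $\ell$ steps, with $W=V$, $\psi=\psi_y$ and $\eta=\gamma^2$. Use the last $\ell$ steps to join the prescribed endpoint, if there is one. By the local limit theorem this has probability at least $c_D/n$. The parity is correct because $\xi$ extends to a path.

On the resulting event, $\mathcal C$ holds and
$$\sum_{k\in U}V(\hat S_k)\le(v+y+\gamma^2)m+2\ell\le s-\gamma^2m.$$
Its intersection with $\mathcal H$ therefore lies in $\mathcal A$. By Lemma 2.3(b),
$$P^\xi(\mathcal C\cap\mathcal A)\ge c_D^2n^{-2}e^{-(\mathcal I-\mu y+C\gamma^2)T}-e^{-AT}.$$
Since $T\ge\log n$, a large $A$ gives (5.4).

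For (5.5), note that $\sigma\le s-\sum_{k\in U}V(\hat S_k)+\gamma^2m$ on $\mathcal H$. Split $U$ into $I$ and at most three other intervals. Apply Lemma 3.1(a) with potential $-\mu V+t(f-\int f\varphi^2)$ on $I$, and $-\mu V$ elsewhere. By Lemma 2.3(a), the integral of the exponential over $\mathcal H$ is at most
$$n^{4d}\exp\big(\mu s/N^2-(\mathcal I+\mu v-C\gamma^2)T+Ct^2|I|/N^2\big).$$
Since $\sigma\le s\le2m$, the integral over $\mathcal H^c$ is at most $e^{(2\mu+2-A)T}$. Take $A$ large and divide by (5.4). ∎

We now find a reservoir with the right budget. For a $\delta$-typical path and $\ell\le j\le n$, summing over intervals $J$ gives
$$\sum_{|J|=j}Y(J)\ge jn\Big(v-\delta-\frac\ell j-\frac{4j}n\Big).\tag{5.6}$$
Indeed, a site counted in (T3) contributes to at least $j-\ell$ terms, unless its block is within $j$ of an end of $\mathbb T$. At most $4j$ sites are exceptional.

Let $\tau$ be the greatest length of an interval throughout which $|\hat S_k|>D$. Let $\mathcal A_{L,\delta}$ be the set of $\delta$-typical paths in $\mathcal A$ with $\sigma\le L$ and $\tau\le L$.

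**Lemma 5.3.** *For each integer $M\ge5$, the following holds for all small $\delta$ (independently of $D$). Let $I$ be an interval of length $L\in[N^2\log n,\delta n]$. For every path in $\mathcal A_{L,\delta}$ there is an anchored $U\supset I$, with at most two components, each of length at least $L$, such that*
$$ML\le m\le2ML,\qquad|s-vm|\le7m/M.$$

*Proof.* Put $j=ML$. By (5.6), some interval $J$ of length $j$ has $Y(J)\ge vj-L$.

By (T2), an interval $J_0$ of length $\lfloor\sqrt\delta n\rfloor$ has
$$Y(J_0)=|R|-|R(J_0^c)|\le(v\sqrt\delta+C\delta)n.$$
The set function $Y$ is superadditive on disjoint sets, and $j\le M\delta n$. So for small $\delta$, some $J\subset J_0$ of length $j$ has $Y(J)\le vj+L$.

Shifting $J$ by one step changes $Y(J)$ by at most one. Hence some $J$ of length $j$ has $|Y(J)-vj|\le L$.

Extend $I$ and $J$ in both directions for as long as the adjacent time $k$ lies in $\mathbb T$ and has $|\hat S_k|>D$. Each of the four extensions adds at most $\tau\le L$ times. The union $U$ of the extended intervals is anchored, and $|U\setminus J|\le5L$. Both $Y(U)-Y(J)$ and $v(m-j)$ lie in $[0,5L]$. So $|Y(U)-vm|\le6L$. Finally $s=Y(U)+\sigma$, with $0\le\sigma\le L$. ∎

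Let $M_0=\max(5,\lceil7/\gamma_0\rceil)$. For $M\ge M_0$ there is $\delta_M>0$ such that, with $\delta=\delta_M$, the pairs $(U,\xi)$ of Lemma 5.3 satisfy the hypotheses of Proposition 5.2 with $\gamma=7/M$.

These hypotheses depend only on $(U,\xi)$. There are at most $n^4$ sets $U$. The paths in $\mathcal A$ that visit the ball of radius $DN$ have $\mathbf P$-measure at most $(3n)^dp_n$. We may therefore sum (5.5) over $(U,\xi)$. For every interval $I$ of length $L\in[N^2\log n,\delta_Mn]$ this gives
$$\mathbf E\Big[\mathbf 1_{\mathcal A_{L,\delta_M}}\,e^{(\mu\sigma+tL\langle f,\pi_I-\varphi^2\rangle)/N^2}\Big]\le n^Cp_n\exp\Big(C_1\Big(\frac1M+t^2\Big)\frac L{N^2}\Big),\tag{5.7}$$
where $C$ and $C_1$ do not depend on $M$ or $D$.

The same summation, using (5.4) and $T\ge\log n$, gives the following.

**Transfer principle.** *Suppose each pair $(U,\xi)$ arising in Lemma 5.3, with $\delta\le\delta_M$, is assigned an event of $P^\xi$-probability at most $e^{-AT}$, with $A$ large. The paths of $\mathcal A_{L,\delta}$ that lie in the event assigned to their own pair have $\mathbf P$-measure at most $n^{C-A}p_n$.*

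## 6. Proof of Theorem 2

We work with the centred path. We use (5.1) and Proposition 4.2 to turn bounds under $\mathbf P$ into statements that hold w.h.p.

**Step 1: there are $D$ and $C_2$ such that w.h.p. $\max(\sigma,\tau)\le C_2N^2\log n$.**

Let $f_0(x)=(1-|x|)_+$ and $c_0=\int f_0\varphi^2>0$. Put
$$t_0=\min(1,c_0/(2C_1)),\qquad g=\min(\mu,t_0c_0/2).$$
Choose $M\ge M_0$ with $C_1/M\le g/2$. Put $\delta=\delta_M/3$, and choose $D$ with $\int_{|x|>D-1}\varphi^2\le\delta$.

For a $\delta$-typical path in $\mathcal A$, (T1) gives $\tau\le2\delta n$. Since $\int(1-e^{-\kappa\varphi^2})=\kappa-\varepsilon$, (T2) gives $\sigma\le2\delta n$. Hence $L:=\max(\sigma,\tau)$ is at most $\delta_Mn$, and the path lies in $\mathcal A_{L,\delta_M}$.

Fix a value $L\ge N^2\log n$. If $\sigma=L$, use (5.7) with $t=0$. If $\tau=L$, some interval $I$ of length $L$ has $\langle f_0,\pi_I\rangle=0$. In that case use (5.7) with $f=f_0$ and $t=-t_0$, and sum over $I$. In both cases the paths concerned have measure at most $n^Cp_ne^{-gL/(2N^2)}$. The sum over $L>C_2N^2\log n$ is $o(p_n)$ for large $C_2$.

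Keep this $D$ from now on. For every fixed $\delta$, w.h.p. the path lies in $\mathcal A_{L,\delta}$ for all $L\ge C_2N^2\log n$.

**Step 2: proof of (i).**

As in the proof of (4.4), it suffices to treat one $f$ with $|f|,\operatorname{Lip}f\le1$ and one precision $\eta'>0$. Take $t=\pm\min(1,\eta'/(2C_1))$, and choose $M$ with $C_1/M\le|t|\eta'/4$. Since $\sigma\ge0$ on $\mathcal A$, (5.7) gives
$$\mathbf P\big(\mathcal A_{L,\delta_M},\ |\langle f,\pi_I-\varphi^2\rangle|>\eta'\big)\le n^Cp_ne^{-|t|\eta'L/(4N^2)}.$$
A union bound covers all intervals with $C_\eta N^2\log n\le|I|\le\delta_Mn$. Proposition 4.1 covers the longer ones.

**Step 3: proof of (ii) and (iii) for short intervals.**

Take $M=M_0$. Choose in turn a small $\eta'$, a large $A$, a small $a$, and a small $\delta$. Let $C_2N^2\log n\le|I|\le\delta n$, and let $U$ be given by Lemma 5.3. Note that $m\le2M_0|I|$.

Let $\Sigma_{\rho,r}$ be the part of $R(U^c)$ lying in those cubes $x+[-r,r)^d$, $x\in2r\mathbb Z^d$, where $R(U^c)$ has density less than $\rho$. These sets are determined by $\xi$, and at most $n(n+1)$ of them are distinct. By Lemma 5.1 and the transfer principle, w.h.p. the following hold with precision $\eta'$, for all these $I$ simultaneously:

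* (5.3) for $U'=I$, $U'=U\setminus I$ and $U'=U$;
* (5.2) for $U'=I$ and every $\Sigma_{\rho,r}$.

By inclusion–exclusion,
$$|R(I)\cap R(U\setminus I)|\le3\eta'm,\qquad\Big||R(I)\cap R(U^c)|-|I|\langle\kappa-V,\pi_I\rangle\Big|\le2\eta'm.\tag{6.1}$$
So $X(I)/|I|$ is within $10M_0\eta'$ of $\langle\kappa-V,\pi_I\rangle$. After increasing $C_\eta$, (i) makes the latter arbitrarily close to $\kappa-v=\theta(0)$. Since $\theta$ is continuous and $\delta$ is small, (ii) follows.

For (iii), write $\Sigma=\Sigma_{\rho,r}$, which contains $R(U^c)\setminus\mathcal V(\rho,r)$. By (6.1) and (5.2), the left side of (iii) is at most
$$4\eta'm+|I|\langle g_\Sigma,\pi_I\rangle,\qquad g_\Sigma=\frac1n\sum_{x\in\Sigma}q_a(\cdot-x/N).$$
Since $|\Sigma|\le n$, the supremum and the Lipschitz constant of $g_\Sigma$ are at most $C_a$. By (i), we may replace $\pi_I$ by $\varphi^2$ with an arbitrarily small error.

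Let $\hat\Sigma=(\Sigma+[0,1)^d)/N$. Since $\varphi^2$ is Lipschitz,
$$\int g_\Sigma\varphi^2\le\int_{\hat\Sigma}\varphi^2+C(a+1/N).$$
The set $\hat\Sigma$ fills at most a fraction $\rho$ of each cube $Q$ of a grid of side $2r/N$. Write $\varphi^2\le2\bar\varphi_Q^2+2(\varphi-\bar\varphi_Q)^2$, where $\bar\varphi_Q$ is the mean on $Q$. Poincaré's inequality on each cube gives
$$\int_{\hat\Sigma}\varphi^2\le2\rho+2\Big(\frac{2r}{\pi N}\Big)^2\int|\nabla\varphi|^2\le2\rho+2d\,\mathcal I\,\frac{r^2}{N^2}.$$
This proves (iii) for $|I|\le\delta n$.

**Step 4: intervals with $|I|>\delta n$.**

Statement (ii) follows from $X(I)=|R(I)|+|R(I^c)|-|R|$ and (T2) with precision $\eta\delta/3$. For (iii), partition $I$ into intervals $I_j$ covered by Step 3, and use
$$R(I)\cap R(I^c)\subset\bigcup_j\big(R(I_j)\cap R(I_j^c)\big).\qquad∎$$

## 7. Proof of Theorem 3

Fix $\gamma>0$ so small that $\psi_{-4\gamma}$ is defined. In particular $4\gamma<v<1$. Put $M=\lceil1/\gamma\rceil$, $L=L_n$, $m=ML$ and $T=m/N^2$.

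Given $\eta$, let $\delta\le\gamma/10$ be small. Let $\mathcal G$ be the set of paths from the origin that lie in $\mathcal A$, are $\delta$-typical after centring, and have $X(I)>2\eta L$ for every interval of length $L$. Since $\eta$ is arbitrary, it suffices to prove $\mathbb P(\mathcal G)=o(p_n)$.

**There are many places to modify a path.** Choose $D$ with $\int_{|x|>D-1}\varphi^2\le\gamma/10$, and take a path in $\mathcal G$. By (5.6) and $Y(U)\le m$, at least $(\gamma-\delta-o(1))n$ intervals $U$ of length $m$ have
$$s\ge Y(U)\ge(v-\gamma)m.$$
By (T1), at most $2\gamma n/5$ intervals of length $m$ fail to be anchored after centring. So at least $\gamma n/3$ intervals $U$ avoid the two ends of $\mathbb T$, have $s\ge(v-\gamma)m$, and are anchored and $\delta$-regular after centring.

Let $\Xi_U$ be the set of restrictions to $U^c$ of the paths in $\mathcal G$ for which $U$ has these properties. Then
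$$\frac{\gamma n}3\,\mathbb P(\mathcal G)\le\sum_U\mathbb P(S|_{U^c}\in\Xi_U).\tag{7.1}$$

**Each modification is cheap.** Fix $\xi\in\Xi_U$, translated so that it is anchored and $\delta$-regular. Let $U^\circ$ be $U$ without its last $\ell$ times. Let $I_U$ be the interval of length $L$ that follows the first $\ell$ times of $U$. Choose $y\in\mathbb R^d$ with $V\ge\kappa-\eta/4$ on the ball $B(y,2)$. Under $P^\xi$, require $\hat S$ to do the following in turn:

1. Be in $B(y,1)$ after $\ell$ steps.
2. Stay in $B(y,2)$ during $I_U$.
3. Be in $B(0,1)$ after $\ell$ more steps.
4. During the rest of $U^\circ$, give $V$ an average of at most $v-3\gamma$, and end in the closed unit ball.

By Donsker's theorem and Lemma 3.1(b), this has probability at least $c_\eta e^{-C_3T}$, where $C_3$ does not depend on $\eta$. Apply Lemma 5.1 with $A>C_3$ and precision $\eta'=\min(\gamma/2,\eta/(10M))$; this fixes $\delta$. Since $T\to\infty$, we may also require (5.3) for $I_U$, $U^\circ\setminus I_U$ and $U^\circ$, losing at most a factor $2$.

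Whatever the last $\ell$ steps are, we then have, as in (6.1),
$$Y(U)\le(v-3\gamma)m+L+3\ell+\eta'm\le s,\qquad X(I_U)\le\eta L/4+5\eta'm+\ell\le\eta L.$$
The last $\ell$ steps realize $\mathcal C$ with probability at least $c/n$, whereas $P^\xi(\mathcal C)\le Cm^{-d/2}\le C/n$. Therefore
$$\mathbb P\big(\mathcal A,\ X(I_U)\le\eta L\ \big|\ S|_{U^c}=\xi\big)\ge c'_\eta e^{-C_3T}.\tag{7.2}$$

**Each modified path is counted few times.** Suppose that $S'$ agrees with some $S\in\mathcal G$ outside an interval $U$ of length $m$. Call an interval $I$ of length $L$ *sparse* if $X(I)\le\eta L$ for $S'$.

Let $I$ be sparse and disjoint from $U$. Then more than $\eta L$ sites of $R(I)$ are visited outside $I$ by $S$ but not by $S'$. The path $S$ visits these sites during $U$. Disjoint sparse intervals give disjoint sets of such sites. So a maximal family of disjoint sparse intervals avoiding $U$ has at most $M/\eta$ members. Every sparse interval meets $U$ or a member of this family. Hence $S'$ has at most $(2+2/\eta)m$ sparse intervals.

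Consequently, for any path, at most $(2+2/\eta)m$ intervals $U$ satisfy both $S|_{U^c}\in\Xi_U$ and $X(I_U)\le\eta L$. Combining this with (7.1) and (7.2), and using $T\le Mc\log n$, we obtain
$$\frac{\mathbb P(\mathcal G)}{p_n}\le C_\eta e^{C_3T}\frac mn\le C'_\eta\,n^{C_3Mc+2/d-1}\log n.$$
This tends to zero when $c<(1-2/d)/(C_3M)$, a bound that does not depend on $\eta$. ∎
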